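\documentclass[reqno]{amsart}
\usepackage[scale=0.75,centering]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{OQ}{Open Question}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal B}
\newcommand{\cT}{\mathcal T}
\newcommand{\sB}{\mathsf B}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\sgn}{sgn}

\title[A nonlinear dynamo in the ideal limit]{A nonlinear dynamo in the ideal limit of the\\ forced magnetohydrodynamic equations}
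\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct mechanical forces for the $3d$ magnetohydrodynamic equations, convergent in $L^{1+\sigma}_tC^\sigma_x$ as the viscosity and resistivity $\nu$ vanish, under which a uniform magnetic seed as weak as $\exp(-\nu^{-c})$ grows to a large-scale field of order one within a fixed time. The forces do not depend on the seed, and the outcome depends on it essentially only through its sign. In the ideal limit a magnetic field is created from zero. The construction joins the mixing and unmixing scheme of \cite{BCCDS} to a saturating $\alpha$-effect.
\end{abstract}

\maketitle

\section{Introduction}

On $\T^3=(\R/2\pi\Z)^3$, the incompressible magnetohydrodynamic equations with equal viscosity and resistivity $\nu>0$ read
\begin{equation}\tag{MHD}\label{MHD}
\begin{aligned}
\p_tu+u\cdot\nabla u-B\cdot\nabla B+\nabla p&=\nu\Delta u+F_\nu,\\
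\p_tB+u\cdot\nabla B-B\cdot\nabla u&=\nu\Delta B,\qquad \diver u=\diver B=0.
\end{aligned}
\end{equation}
Here $u$ is the velocity and $B$ is the magnetic field. The force $F_\nu$ is mechanical: the induction equation has no source. The case $\nu=0$ is \emph{ideal MHD}. We start from a fluid at rest in a weak uniform field,
\begin{equation}\label{data}
u(0,\cdot)=0,\qquad B(0,\cdot)=\eps e_2 .
\end{equation}
For $\eps=0$ there is a solution with $B\equiv0$. The \emph{nonlinear dynamo problem}, in the form considered here, is the following question. Can a vanishing seed acquire an energy comparable with that of the flow, in a time that stays bounded as $\nu\to0$? The question of how far a turbulent flow can amplify a weak field goes back to Batchelor \cite{Bat} and to Schl\"uter and Biermann \cite{SB}. Physical arguments and simulations suggest a positive answer, see \cite{Eyi,Ber} and the review \cite{Rin}.

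The closest rigorous results that we know are of three kinds.
\begin{itemize}
\item[(i)] In the \emph{kinematic} problem $u$ is prescribed and only the linear induction equation is solved. For recent constructions of fast dynamos see, among others, \cite{CZSV,Row}.
\item[(ii)] Instability theorems for the full system, such as \cite{FV,GVR}, describe the departure from a non-magnetic state. They do not give a magnetic energy of order one uniformly in $\nu$.
\item[(iii)] Convex integration gives weak solutions of ideal MHD in which a field appears from zero \cite{FLS,BBV}. These are not obtained as limits of regular solutions of \eqref{MHD}. Such limits obey extra constraints: they conserve magnetic helicity, and in two dimensions they conserve the mean-square potential, which forbids the creation of a field \cite{FL}.
\end{itemize}

We work with the class of forces used by Bru\`e and De Lellis \cite{BDL}, and by Bru\`e, Colombo, Crippa, De Lellis and Sorella \cite{BCCDS}, to study anomalous dissipation for the Navier--Stokes equations (see also \cite{JS,CP}). Namely, for some $\sigma>0$ we ask that
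\begin{equation}\label{force}
F_\nu\to F_0\quad\text{in }L^{1+\sigma}((0,6);C^\sigma(\T^3))\quad\text{as }\nu\to0 .
\end{equation}
Our main result answers the question above positively in this class. To our knowledge it is the first such example for the full nonlinear system.

\begin{maintheorem}[Nonlinear dynamo]\label{tA}
Let $\delta\in(0,1)$. There exist $\sigma,C_*,\nu_0>0$, a smooth divergence-free field $B_*$ with $\|B_*\|_{L^2}=1$, and divergence-free forces $F_\nu\in C^\infty([0,6]\times\T^3)$ satisfying \eqref{force}, with the following property. Whenever $0<\nu<\nu_0$ and
\begin{equation}\label{range}
\exp\big(-\nu^{-1/600}\big)\le|\eps|\le\exp\big(-|\log\nu|^{C_*}\big),
\end{equation}
the problem \eqref{MHD}--\eqref{data} has a unique smooth solution on $[0,6]$, and:
\begin{itemize}
\item $u$ and $B$ are bounded in $L^\infty$, uniformly in $\nu$ and $\eps$;
\item $\|u(3)\|_{L^2}\to1$, and $\sup_{t\le T}\|B(t)\|_{L^2}\to0$ for every $T<4$, as $\nu\to0$ and uniformly in $\eps$;
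\item for $11/2\le t\le6$,
\begin{equation}\label{main}
\|u(t)\|_{L^2}+\|B(t)-\sgn(\eps)B_*\|_{L^2}\le\delta .
\end{equation}
\end{itemize}
\end{maintheorem}

Thus almost all the kinetic energy present at time $3$ is found at the end in a magnetic field whose scale does not depend on $\nu$. One force serves all the seeds in \eqref{range}, and it does not determine the polarity of the final field.

\begin{remark}
The limiting flow has to be rough. If the forced Euler equations with force $F_0$ and zero datum had a solution in $L^1_tW^{1,\infty}_x$, the relative energy inequality would give $B\to0$ in $L^\infty_tL^2_x$ as $\nu,\eps\to0$.
\end{remark}

\begin{remark}\label{limits}
We point out what Theorem \ref{tA} does not give. The forces are designed, they depend on $\nu$, and they are not uniformly bounded in time. One of their terms, which tends to zero in the norm of \eqref{force}, balances the Lorentz force of a weak planar field whose shape is the same, up to sign, for all seeds. The seed is uniform, the magnetic Prandtl number is one, and nothing is claimed about long-time averages.
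\end{remark}

\begin{OQ}
Does Theorem \ref{tA} hold with a force independent of $\nu$, or for seeds with a generic spatial profile?
\end{OQ}

\subsection{The ideal limit and lack of selection}

The data \eqref{data} tend to zero with $\nu$, faster than any power. Nevertheless the limit of the solutions is magnetized, and it is not unique.

\begin{maintheorem}[Creation of a field in the ideal limit]\label{tB}
In the setting of Theorem \ref{tA}, every sequence of viscosities tending to zero has a subsequence $\nu_j$ for which there is a bounded weak solution $(u^0,B^0)$ of ideal MHD, with force $F_0$ and zero initial datum, such that:
\begin{itemize}
\item[(i)] $B^0(t)=0$ for a.e.\ $t\in(0,4)$, and $\|B^0(t)-B_*\|_{L^2}\le\delta$ for a.e.\ $t\in(5,6)$;
\item[(ii)] for any seeds $\eps_j$ that satisfy \eqref{range} with $\nu=\nu_j$ and have a common sign $\pm$, the solutions of \eqref{MHD}--\eqref{data} converge weakly$^*$ in $L^\infty$ to $(u^0,\pm B^0)$.
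\end{itemize}
\end{maintheorem}

The next statement follows at once, because its seeds almost surely satisfy \eqref{range} for large $j$.

\begin{corollary}[Spontaneous stochasticity]
Let $\omega$ be a symmetric real random variable with no atom at $0$, and let $\eps_j=\omega\exp(-\nu_j^{-1/1000})$. Then the corresponding solutions converge almost surely, weakly$^*$ in $L^\infty$, to a limit that equals $(u^0,B^0)$ or $(u^0,-B^0)$, each with probability $1/2$. The law of the limit does not depend on the law of $\omega$.
\end{corollary}

This is an instance of the universal randomness conjectured for turbulent flows in \cite{Lor,BMEG}, although our random perturbation is much more special than thermal noise.

\section{Strategy of the proof}

The Els\"asser variables $z^\pm=u\pm B$ turn \eqref{MHD} into
\begin{equation}\label{Els}
\p_tz^\pm+\mathbb P(z^\mp\cdot\nabla z^\pm)=\nu\Delta z^\pm+F_\nu,
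\end{equation}
where $\mathbb P$ is the Leray projector. Following \cite{BDL,BCCDS}, we look at $2+\frac12$-dimensional solutions. Let $u=(v,\theta)$ and $B=(b,\beta)$ be independent of $x_3$, with $b=\nabla^\perp A=(-\p_2A,\p_1A)$. The planar velocity $v$ can be prescribed through the force. The potential $A$ and the vertical components $\zeta^\pm=\theta\pm\beta$ are then passive scalars:
\begin{equation}\label{scalars}
\p_tA+v\cdot\nabla A=\nu\Delta A,\qquad
\p_t\zeta^\pm+(v\mp b)\cdot\nabla\zeta^\pm=\nu\Delta\zeta^\pm+F_{\nu,3}.
\end{equation}
In \cite{BCCDS}, building on \cite{CCS}, alternating shears of small amplitude carry the vertical velocity to very small scales, and the time-reversed shears bring it back. What comes back depends on the viscosity, and this gives lack of selection. In \eqref{scalars} there are \emph{two} copies of the scalar, and the magnetic field $\beta$ is half their difference. If the two copies come back differently, a field has been created.

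A very weak $b$ is enough for this. Suppose that $A\approx K\nu\sin(\lambda x_1)$, with $K$ large, and that $\zeta^\pm\approx\varphi(\lambda x_1)\sin(\lambda x_2)$. In a time of order $(K\nu\lambda^2)^{-1}$, too short for diffusion to matter, $b$ moves the two copies by a quarter of a wavelength in opposite directions. They then have opposite signs, so that the kinetic energy has become magnetic. The reversed shears return it to the scale $1$.

This needs $A$ of size $\nu$, far above the seeds in \eqref{range}, and planar flows cannot amplify $A$ \cite{Zel}. We therefore begin with a three-dimensional amplifier at a very small scale. It uses the classical $\alpha$-effect \cite{SKR} and its quenching by the growing field \cite{Mof,GS}. We prove that it has two attracting states $\pm$, and that every seed in \eqref{range} is carried extremely close to one of them. This is why the rest of the force can be chosen without knowing the seed. The schedule is:
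\begin{center}
\begin{tabular}{ll}
$t\approx1$ & the seed is amplified and saturates, at a scale close to $\nu^{9/10}$;\\
$1<t<2$ & $A$ is unmixed to the scale $1$;\\
$2<t<3$ & a smooth force creates the vertical velocity;\\
$3<t<4$ & $A$ and $\zeta^\pm$ are mixed down to a scale close to $\nu^{1/2}$;\\
$t\approx4$ & kinetic energy is converted into magnetic energy;\\
$4<t<5$ & $\zeta^\pm$ are unmixed to the scale $1$.
\end{tabular}
\end{center}

Throughout, $C$ denotes absolute constants and $L=|\log\nu|$. Constants hidden in $\lesssim$ may depend on the parameters that are kept fixed, but never on $\nu$, $\eps$, $N$ or $q$. We write $\|\cdot\|_p$ for the norm of $L^p(\T^3)$, also for functions of fewer variables.

\section{Construction and main properties of the \texorpdfstring{$2d$}{2d} velocity field}

We need a cascade that rescales every smooth function, not only a special one. Cascades of this general type go back to Depauw \cite{Dep}, and one that acts on all data is used in \cite{HCR}. We give a direct construction with shears.

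\subsection{Choice of the parameters}

Given an integer $q_0\ge2$, set
\[
M_q=(q+q_0)^4,\qquad\lambda_0=1,\qquad\lambda_{q+1}=M_q\lambda_q,\qquad T_q=c_0\lambda_q^{-19/20},\qquad s_q=\sum_{p<q}T_p,
\]
where $c_0$ is such that $s_q\to1$. Note that $1-s_q\le2T_q$, and that $\lambda_q\le\nu^{-1}$ implies $q\lesssim L$ and $M_q\lesssim L^4$. For a function $g$ on $\T^2$ we put $g_q(x)=g(\lambda_qx_1,\lambda_qx_2)$ if $q$ is even, and $g_q(x)=g(\lambda_qx_2,\lambda_qx_1)$ if $q$ is odd.

\subsection{Construction of the velocity field}

\begin{prop}\label{cascade}
There is a smooth divergence-free field $U$ on $[0,1)\times\T^2$ with the following properties on each interval $I_q=[s_q,s_{q+1}]$.
\begin{enumerate}
\item (Shear flow) At each time $U$ is a horizontal or vertical shear, and it vanishes near the endpoints of $I_q$.
\item (Regularity) $\|\p_t^\ell\nabla^jU\|_\infty\lesssim M_q^C\lambda_q^{j-1}T_q^{-1-\ell}$ for $j\le10$ and $\ell\le1$.
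\item (Change of scale) For $g\in C^2(\T^2)$, the solution of $\p_t\psi_q+U\cdot\nabla\psi_q=0$, $\psi_q(s_q)=g_q$, satisfies
\[
\|\nabla^j\psi_q\|_\infty\lesssim\|g\|_{C^2}M_q^C\lambda_q^j\quad(j=1,2),\qquad
\|\psi_q(s_{q+1})-g_{q+1}\|_2\le C\|g\|_{C^1}M_q^{-1/2}.
\]
\end{enumerate}
\end{prop}

\begin{proof}
Write $M=M_q$. Let $S$ and $\bar S$ be the $2\pi$-periodic functions equal to $y$ and to $\frac{2\pi}M\lfloor\frac{My}{2\pi}\rfloor$ for $y\in[0,2\pi)$. Let $\Psi$ be the map of $\T^2$ obtained by performing, in this order, the four shears
\[
x_2\leftarrow x_2-\frac{S(x_1)}M,\qquad x_1\leftarrow x_1-\frac{S(x_2)}M,\qquad
x_1\leftarrow x_1+\bar S(Mx_2),\qquad x_2\leftarrow x_2+S(Mx_1).
\]
We compute modulo $2\pi$. The first two shears send $x$ to a point $x'=x+O(1/M)$ with $Mx_2'=Mx_2-x_1$ and $Mx_1'=Mx_1-x_2'$. The third does not change $M$ times the first coordinate, and it turns that coordinate into $x_1'+Mx_2'+O(1/M)=Mx_2+O(1/M)$. The fourth turns the second coordinate into $x_2'+Mx_1'=Mx_1$. Hence
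\begin{equation}\label{Psi}
\Psi(x)=(Mx_2,Mx_1)+O(1/M).
\end{equation}
Now smooth $S$ and $\bar S$ within distance $M^{-2}$ of their jumps. Since shears preserve area, \eqref{Psi} still holds outside a set of measure $C/M$. The profiles have derivatives of order at most $10$ bounded by $CM^C$.

On the four quarters of $I_q$ perform the inverses of the four shears, in reverse order, rescaled to the period $2\pi/\lambda_q$ and with smooth time profiles. This defines $U$. If $g_q=\hat g(\lambda_q\cdot)$, then $\psi_q(s_{q+1},x)=\hat g(\Psi(\lambda_qx))$. All the claims follow.
\end{proof}

We shall often use the following consequence of the energy identity. If $\p_t\zeta+w\cdot\nabla\zeta=\nu\Delta\zeta+h$ with $\diver w=0$, and $\psi$ is smooth, then
\begin{equation}\label{compare}
\frac d{dt}\|\zeta-\psi\|_2\le\|\p_t\psi+w\cdot\nabla\psi-\nu\Delta\psi-h\|_2 .
\end{equation}

\begin{lemma}\label{transfer}
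Let $J=J(\nu)$ be even, with $\nu\lambda_J^2T_J\le\nu^{1/20}$. Let $b$ be divergence-free with $\|b\|_{L^2_{t,x}}\lesssim\nu^{1/2}$, and let $\p_t\zeta+(U+b)\cdot\nabla\zeta=\nu\Delta\zeta$ on $[0,s_J]$. Then, for fixed $g\in C^2(\T^2)$ and $\nu\to0$,
\[
\|\zeta(s_J)-g_J\|_2\le\|\zeta(0)-g\|_2+Cq_0^{-1}\|g\|_{C^1}+o(1).
\]
If $U(t)$ is replaced by $-U(s_J-t)$, the same holds with $g$ and $g_J$ exchanged.
\end{lemma}

\begin{proof}
Apply \eqref{compare} on $I_q$ with $\psi=\psi_q$. The integral of the right-hand side is
\[
\lesssim M_q^C\big(\nu\lambda_q^2T_q+(\nu\lambda_q^2T_q)^{1/2}\big),
\]
and the sum over $q<J$ is $\lesssim L^C\nu^{1/40}$. The mismatches at the endpoints add up to at most $C\|g\|_{C^1}\sum_qM_q^{-1/2}\le Cq_0^{-1}\|g\|_{C^1}$. For the reversed field use the time reversals of the $\psi_q$.
\end{proof}

\section{Amplification and saturation of the seed}\label{sec:amp}

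We first record a stability estimate.

\begin{lemma}\label{stab}
Let $z=(z^+,z^-)$ be a smooth solution of \eqref{Els} on $[t_0,t_1]$, and let $R\ge2$ bound $\nu^{-1}$, $t_1-t_0$ and $\sup_t\|z\|_{C^3}$. Suppose that the solution operators of the linearized system
\begin{equation}\label{lin}
\p_te^\pm+\mathbb P(z^\mp\cdot\nabla e^\pm+e^\mp\cdot\nabla z^\pm)=\nu\Delta e^\pm
\end{equation}
are bounded in $L^2$ by $\Lambda\ge1$ on all subintervals. If a smooth divergence-free datum is at distance $d\le(R\Lambda)^{-C}$ from $z(t_0)$ in $H^2$, then the solution with that datum and the same force is smooth on $[t_0,t_1]$ and stays at distance at most $(R\Lambda)^Cd$ from $z$ in $H^2$. If $z$ and the datum have a common period in $x_3$, the bound $\Lambda$ is needed only for perturbations with that period.
\end{lemma}

\begin{proof}
On intervals of length $R^{-C}$, energy estimates bound the solution operator of \eqref{lin} from $H^{2-j}$ to $H^2$ by $C(\nu(t-s))^{-j/2}$, for $j=0,1,2$. Together with the $L^2$ bound, this gives on all subintervals the bounds $R^C\Lambda$ on $H^2$ and $R^C\Lambda(t-s)^{-1/2}$ from $H^1$ to $H^2$. The difference $e$ of the two solutions solves \eqref{lin} with the source $-\mathbb P(e^\mp\cdot\nabla e^\pm)$, whose $H^1$ norm is at most $C\|e\|_{H^2}^2$. Duhamel's formula gives $\sup\|e\|_{H^2}\le R^C\Lambda(d+\sup\|e\|_{H^2}^2)$, and a continuity argument concludes.
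\end{proof}

One can always take $\Lambda=\exp(C\int\|\nabla z\|_\infty dt)$. In the rest of this section the viscosity is equal to $1$. The goal is the following.

\begin{prop}\label{amp}
Let $K\ge1$ and $\delta_1\in(0,1)$. For every large integer $N$ there exist:
\begin{itemize}
\item[(a)] a time $\tau_N\le N$ and a smooth divergence-free force $f_N$, compactly supported in time in $(0,\tau_N)$ and $2\pi/N$-periodic in $x_2$ and $x_3$, with $\sup_t\|f_N\|_{C^1}\le N^7$;
\item[(b)] a smooth mean-free field $\bar B=(0,\bar B_2(x_1),\bar B_3(x_1))$ with $\|\bar B-K\cos x_1\,e_2\|_{C^{10}}\le\delta_1K$;
\end{itemize}
such that, for $\exp(-N^{1/5})\le|\eps|\le1$, the solution of \eqref{MHD}--\eqref{data} with $\nu=1$ and force $f_N$ is smooth on $[0,\tau_N]$, is bounded by $N^3$, and satisfies
\[
\|u(\tau_N)\|_{H^2}+\|B(\tau_N)-\sgn(\eps)\bar B\|_{H^2}\lesssim|\eps|.
\]
\end{prop}

\subsection{One cycle}

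Let $\mathcal A$ be the space of pairs of complex fields $Z^\pm=(0,Z_2^\pm(x_1),Z_3^\pm(x_1))$, normed by the sum of the moduli of the Fourier coefficients. We write $\sB_j=\frac12(Z_j^+-Z_j^-)$ for the magnetic components. The nonlinear term of \eqref{Els} vanishes on such fields.

Fix $\chi\in C_c^\infty(0,1)$ with $\chi\ge0$ and $\int\chi=1$. Given $\tau\ge1$ and a real trigonometric polynomial $G(x_1)$, a \emph{cycle} is the solution of \eqref{Els} on $[-1,\tau]$ with $z(-1)=NZ$ and with force
\begin{equation}\label{pulse}
f=N^3\chi(N^3t)\Big(N^{1/2}\cos(Nx_2)\,e_1+N^{5/2}G(x_1)\sin(Nx_2)\,e_3\Big).
\end{equation}
It does not depend on $x_3$. Denote by $\langle\cdot\rangle$ the average in $x_2$, and set $\Phi_N(Z)=N^{-1}\langle z(\tau)\rangle$.

\begin{lemma}\label{cycle}
There is an absolute $\rho>0$ such that, for fixed $\tau$ and $G$ and for large $N$, the cycle exists for $\|Z\|_{\mathcal A}\le\rho$ and satisfies
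\begin{equation}\label{cyclebounds}
\|z\|_\infty\lesssim N^{5/2},\quad\|z\|_{C^3_x}\lesssim N^6,\quad
\int_{-1}^\tau\|\nabla z\|_\infty dt\lesssim N^{3/2},\quad
\|z(\tau)-N\Phi_N(Z)\|_{H^2}\le e^{-N^2/3},
\end{equation}
where the $C^3_x$ and gradient bounds are for $Z$ bounded in $C^3$. The map $\Phi_N$ is holomorphic on this ball, preserves mean values, and $\Phi_N(0)=0$. As $N\to\infty$ it converges in $C^3(\T)$, uniformly on the ball, to the map
\begin{equation}\label{Phi}
\Phi(Z)_2^\pm=e^{(\tau+1)\p_1^2}Z_2^\pm,\qquad
\Phi(Z)_3^\pm=e^{(\tau+1)\p_1^2}Z_3^\pm\mp\tfrac14e^{\tau\p_1^2}\p_1\big[G\,h(e^{\p_1^2}\sB_2)\big],
\end{equation}
where $h(y)=y/(1+y^2)$.
\end{lemma}

\begin{proof}
Put $V(t)=e^{(t+1)\p_1^2}Z$. Then $z=NV$ for $t\le0$. For $t\ge0$ we look for $z=NV+w$, with $w$ independent of $x_3$ and $2\pi/N$-periodic in $x_2$. We call a Fourier mode $k$ \emph{slow} if $k_2=0$ and \emph{fast} otherwise, and split $w=w_s+w_f$ accordingly. The subscript $h$ denotes the first two components. For $\alpha\in\{\frac12,1\}$ let
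\[
\tn w_\alpha=\sum_ke^{\alpha|k_1|+|k_2|/N}\sup_{t\ge0}m_k(t)|\hat w_k(t)|,
\]
where $m_k=1$ for slow modes and $m_k=e^{N^2t/2}$ for fast modes. We have $\tn V_1\le C\rho$.

\emph{Step 1: existence.} For divergence-free $y$ let $\cB(y,w)=\int_0^te^{(t-t')\Delta}\mathbb P(y\cdot\nabla w)\,dt'$. Our slow fields have zero first component, so $\cB$ vanishes on pairs of slow fields. For a fast mode $k$ and for a slow mode $k$, respectively,
\[
|k|\int_0^te^{-|k|^2(t-t')}e^{-N^2t'/2}dt'\le\frac2Ne^{-N^2t/2},\qquad
|k|\int_0^te^{-|k|^2(t-t')}e^{-N^2t'}dt'\le\min\Big(\frac1{|k|},\frac{|k|}{N^2}\Big)\le\frac1N.
\]
Writing $y\cdot\nabla w$ in divergence form, we obtain
\begin{equation}\label{bil}
\tn{\cB(y,w)}_\alpha\le CN^{-1}\tn{y_h}_\alpha\tn w_\alpha .
\end{equation}
With $w^0=\int_0^te^{(t-t')\Delta}f\,dt'$, the equation for $w$ is
\begin{equation}\label{fix}
w^\pm=w^0-\cB(NV^\mp,w^\pm)-\cB(w^\mp,NV^\pm)-\cB(w^\mp,w^\pm),
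\end{equation}
where $\tn{w_h^0}_1\lesssim N^{1/2}$ and $\tn{w_3^0}_1\lesssim N^{5/2}$. The horizontal part of \eqref{fix} is closed. By \eqref{bil} it is a contraction if $\rho$ is small and $N$ is large. The vertical part is then linear, and it is a contraction too. We get a solution, holomorphic in $Z$, with
\[
\tn{w_h}_1\lesssim N^{1/2},\qquad\tn{w_{h,s}}_1\lesssim1,\qquad\tn{w_3}_1\lesssim N^{5/2}.
\]
The slow vertical part is
\begin{equation}\label{slow}
w_{3,s}^\pm(t)=-\int_0^te^{(t-t')\p_1^2}\p_1\langle w_{1,f}^\mp\,w_{3,f}^\pm\rangle\,dt',
\end{equation}
so $\tn{w_{3,s}}_{1/2}\lesssim N^3N^{-2}=N$. These bounds give \eqref{cyclebounds}. Mean values are clearly preserved. If $Z=0$, then $w_h=w_h^0$ is a shear in the direction $e_1$, even in $x_2$. Hence $w_3$ is odd in $x_2$, and $\Phi_N(0)=0$.

\emph{Step 2: the limit.} Let $Y^\pm=V_2^\pm(0)$. With $s=N^2(t-t')$, define
\[
\begin{pmatrix}W^\pm\\ \Xi^\pm\end{pmatrix}(t)=\int_0^tN^3\chi(N^3t')\,e^{-s}
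\begin{pmatrix}N^{1/2}\cos(Nx_2-sY^\mp)\\ N^{5/2}G\sin(Nx_2-sY^\mp)\end{pmatrix}dt' .
\]
These functions solve $(\p_t-\p_2^2+NY^\mp\p_2)(W^\pm,\Xi^\pm)=(f_1,f_3)$. Expanding in powers of $Y^\mp$, and using $e^{-s/2}s^j/j!\le2^j$, we see that $\tn W_1\lesssim N^{1/2}$ and $\tn\Xi_1\lesssim N^{5/2}$.

We compare $We_1$ with $w_{h,f}$, and $\Xi$ with $w_{3,f}$, in the norm $\tn\cdot_{1/2}$. Passing from $\alpha=1$ to $\alpha=\frac12$ makes derivatives in $x_1$ cost only a constant. The equations differ by the following terms, whose sizes after integration in time are given relative to $N^{1/2}$ and $N^{5/2}$, respectively:
\begin{itemize}
\item $\p_1^2W$, $\p_1^2\Xi$ and the terms containing $V_2(t)-V_2(0)$, of relative size $N^{-2}$;
\item the gradient part of $NV_2\p_2W e_1$, which carries a multiplier bounded by $|k_1|/N$, and the term $Nw_1\p_1V$, both of relative size at most $N^{-1}$;
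\item the quadratic term in \eqref{fix}, of relative size $N^{-1/2}$ by \eqref{bil}.
\end{itemize}
Since $\cB(NV^\mp,\cdot)$ is a contraction, it follows that $\tn{w_{h,f}-We_1}_{1/2}\lesssim1$ and $\tn{w_{3,f}-\Xi}_{1/2}\lesssim N^2$.

Insert this in \eqref{slow} and change variable to $N^2t'$. In that variable the pulse has length $1/N$. Thus $N^{-1}w_{3,s}^\pm(\tau)$ converges in $C^3$, uniformly in $Z$, to $-e^{\tau\p_1^2}\p_1$ applied to
\[
G\int_0^\infty e^{-2s}\big\langle\cos(Nx_2-sY^\pm)\sin(Nx_2-sY^\mp)\big\rangle ds
=\frac G2\int_0^\infty e^{-2s}\sin\big(s(Y^\pm-Y^\mp)\big)ds=\pm\frac G4\,h(e^{\p_1^2}\sB_2).
\]
Since $N^{-1}w_{h,s}\to0$, this proves \eqref{Phi}.
\end{proof}

\subsection{Proof of Proposition \ref{amp}}

By the symmetry $B\mapsto-B$ of \eqref{MHD} we may assume $\eps>0$. Put $\eps'=\eps/N$.

A cycle produces $\sB_3$ from $\sB_2$. To close the loop, we exchange $x_2$ with $x_3$ and shift $x_1$ by $\pi/2$ after each cycle. On $\mathcal A$ this isometry acts by $(\mathcal RZ)_2=Z_3(\cdot+\pi/2)$ and $(\mathcal RZ)_3=Z_2(\cdot+\pi/2)$, and $\mathcal R^4$ is the identity. We run $n=4\lfloor N^{1/4}/4\rfloor$ cycles, each in the coordinates left by the previous one. The first uses $G=4C_1e^{\tau+1}\cos x_1$. All the others use
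\[
G=4(1+\mu)e^{\tau+1}H,\qquad H=\tfrac12+\cos2x_1,
\]
and we set $\cT_N=\mathcal R\Phi_N$ for this choice. Let $Z_0$ be the state $Z_2^\pm=\pm\eps'$, $Z_3^\pm=0$, and let $Z_{k+1}=\mathcal R\Phi_N(Z_k)$ be its orbit. The constants are chosen in the order $\mu$, $\kappa$, $\tau$, $C_1$, $N$, where $\kappa$ is introduced below.

\emph{Step 1: the limiting map.} Let $\Pi$ be the projection onto $\cos x_1$ and $\sin x_1$. Let $N\to\infty$ and then $\tau\to\infty$. By \eqref{Phi}, on mean-free states $\cT_N$ converges uniformly to the map $\cT$ whose only nonzero component is the magnetic one
\[
\sB_2^{\rm new}=-(1+\mu)e\,\big(\p_1\Pi[H\,h(e^{\p_1^2}\sB_2)]\big)(\cdot+\pi/2).
\]
By Cauchy's estimates, the derivatives converge on the ball of radius $\rho/2$, and the second derivatives are bounded there by an absolute constant.

We write a real mean-free state as $(a,r)$, where $e\,a$ is the coefficient of $\cos x_1$ in $\sB_2$. The remainder is $r=(r',r'')$, where $r'$ is the coefficient of $\sin x_1$ in $\sB_2$. We use the norm $|a|+\|r\|$, with $\|r\|=|r'|+D\|r''\|_{\mathcal A}$. By parity, $\cT(a,0)=(P(a),0)$, where
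\[
P(a)=\frac{1+\mu}\pi\int_0^{2\pi}H(x)\,h(a\cos x)\cos x\,dx=(1+\mu)\Big(a-\frac78a^3+O(a^5)\Big).
\]
Moreover, $\Pi[H\sin x_1]=0$, and $\cT$ takes values in $\{r''=0\}$. Hence we can fix an absolute $D$ such that $\|\p_r\cT\|\le1/8$ on a small ball of absolute radius.

Fix an absolute $\mu>0$ so small that the following hold, with $\bar a=(8\mu/7)^{1/2}$ and $I=[0.9\bar a,1.1\bar a]$. The set $\{|a|+\|r\|\le2\bar a\}$ lies well inside that ball, $P$ is increasing on $[0,1.1\bar a]$, and
\begin{equation}\label{P}
\begin{gathered}
(1+\tfrac\mu6)a\le P(a)\le(1+\mu)a\ \text{ on }[0,0.9\bar a],\\
P(1.1\bar a)\le(1-\tfrac\mu6)\,1.1\bar a,\qquad0<P'\le1-\tfrac54\mu\ \text{ on }I .
\end{gathered}
\end{equation}
Given a small $\kappa\le\mu/100$, take $\tau$ and then $N$ so large that $\cT_N$ is $\kappa$-close to $\cT$ in $C^1$.

\emph{Step 2: growth.} Let $(a_k,r_k)$ be the mean-free part of $Z_k$. The mean of $Z_k$ has size at most $C\eps'$. On the ball of radius $\rho$ the mean-free part of $\cT_N$ is bounded by an absolute constant, by \eqref{Phi}, and so it is $C$-Lipschitz on the half ball. Therefore, for $k\ge1$ and as long as the orbit stays in the small ball,
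\begin{equation}\label{pseudo}
(a_{k+1},r_{k+1})=\cT_N(a_k,r_k)+E_k,\qquad\|E_k\|\le C_2\eps',
\end{equation}
with $C_2$ absolute. Since $\cT_N(0)=0$, this gives
\[
|a_{k+1}-P(a_k)|+\|r_{k+1}\|\le\kappa|a_k|+\tfrac14\|r_k\|+C_2\eps' .
\]
For the first cycle, \eqref{Phi}, the convergence of the derivatives and $\Phi_N(0)=0$ give $a_1=(C_1+o(1))\eps'$ and $\|r_1\|=o(\eps')$ as $N\to\infty$. Choose $C_1=2C_2/\kappa$, so that $C_2\eps'\le\kappa a_1$.

We claim that $a_1\le a_k\le1.1\bar a$ and $\|r_k\|\le4\kappa a_k$ for all $k\ge1$. Indeed, these inequalities at the step $k$ give
\[
|a_{k+1}-P(a_k)|+\|r_{k+1}\|\le3\kappa a_k .
\]
By \eqref{P}, if $a_k\le0.9\bar a$ then $(1+\mu/8)a_k\le a_{k+1}\le1.1\bar a$, and if $a_k\in I$ then $a_{k+1}\in I$. In both cases $a_{k+1}\ge\frac34a_k$, and the claim follows. It also follows that, after $C\log(1/\eps')\le n/2$ steps, the orbit has entered for good the convex set
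\[
\mathcal D=\{a\in I,\ \|r\|\le4\kappa a\}.
\]

\emph{Step 3: saturation.} The same computation, with $E_k=0$, shows that $\cT_N(\mathcal D)\subset\mathcal D$. On $\mathcal D$ we have $\|\p_r\cT_N\|\le1/4$ and, if $\kappa$ is small,
\[
\|\p_a\cT_N\|\le P'(a)+\kappa+C\|r\|\le1-\mu .
\]
Thus $\cT_N$ is a contraction of $\mathcal D$. Its fixed point $Z_*=(a_*,r_*)$ does not depend on $\eps$. By \eqref{pseudo} and $\eps\ge\exp(-N^{1/5})$,
\begin{equation}\label{conv}
\|Z_n-Z_*\|_{\mathcal A}\lesssim(1-\mu)^{n/2}+\eps'\lesssim\eps' .
\end{equation}

\emph{Step 4: conclusion.} Let $u_*$ and $\sB_*$ be the velocity and magnetic parts of $Z_*$. After the last cycle we reset the clock and wait for the time $\tau'=\log(Nea_*/K)$. During this time we apply the force $N\chi_1'(t)e^{t\p_1^2}u_*$, where $\chi_1$ passes smoothly from $1$ to $0$ inside $(0,1)$. Together with the pulses \eqref{pulse}, this defines $f_N$ and $\tau_N$, and (a) holds.

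Starting from $NZ_*$, the waiting period ends with zero velocity and with the field $\bar B=Ne^{\tau'\p_1^2}\sB_*$. Since $\|r_*\|\le4\kappa a_*$, property (b) holds if $\kappa$ is small in terms of $\delta_1$. The evolution of fields in $\mathcal A$ is linear. So, by \eqref{conv}, the solution starting from $NZ_n$ ends at distance $\lesssim\eps$ from $(0,\bar B)$ in $H^2$.

It remains to account for the fast modes, which we discarded at the end of each cycle. All the $Z_k$ are bounded in $C^3$. By \eqref{cyclebounds}, each discarded term is at most $e^{-N^2/3}$ in $H^2$. By Lemma \ref{stab}, each cycle, and the waiting period, amplifies errors by at most $\exp(O(N^{3/2}))$. As $n\le N^{1/4}$, the true solution is smooth and stays within $e^{-N^2/4}\le\eps$ of the piecewise solution just described. \qed

\section{Solution of the forced \texorpdfstring{$3d$}{3d} MHD equations}\label{sec:ref}

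We now define the force and a reference solution, neither of which depends on $\eps$. Fix $\delta\in(0,1)$. Choose $\varphi\in C^\infty(\T)$, supported where $1-\cos x_1\le\delta/40$, such that
\[
\theta_*=\varphi(x_1)\sin x_2,\qquad\beta_*=\varphi(x_1)\cos x_2
\]
have unit norm in $L^2(\T^3)$. Set $B_*=\beta_*e_3$. The parameters $K$, $\delta_1$ and $q_0$ will be fixed in Section \ref{sec:proof}, depending only on $\delta$.

For small $\nu$, let $N=\lfloor\nu^{-1/100}\rfloor$. Let $Q$ and $J$ be the smallest even integers with $\lambda_Q\ge\nu^{-9/10}$ and $\nu\lambda_J^2\ge L$, and write $\lambda=\lambda_Q$. Then
\[
\lambda\lesssim L^C\nu^{-9/10},\qquad\lambda_J\lesssim L^C\nu^{-1/2},
\]
and both $Q$ and $J$ satisfy the hypothesis of Lemma \ref{transfer}. Define the times
\[
t_a=2-s_Q,\qquad t_c=3+s_J,\qquad T_c=\frac\pi{2K\nu\lambda_J^2},\qquad t_e=t_c+T_c+s_J .
\]
As $\nu\to0$ they tend to $1$, $4$, $0$ and $5$, respectively.

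\emph{Before $t_a$.} Let $t_0=t_a-\tau_N/(\nu\lambda^2)>0$. With $f_N$ from Proposition \ref{amp}, extended by zero, we set
\begin{equation}\label{F1}
F_\nu(t,x)=\nu^2\lambda^3f_N\big(\nu\lambda^2(t-t_0),\lambda x\big),\qquad0\le t\le t_a .
\end{equation}

\emph{After $t_a$.} Let
\[
v(t)=\begin{cases}-U(2-t)&t\in[t_a,2],\\ U(t-3)&t\in[3,t_c],\\ -U(t_e-t)&t\in[t_c+T_c,t_e],\\ 0&\text{otherwise.}\end{cases}
\]
Let $\chi_2$ pass smoothly from $0$ to $1$ inside $(2,3)$. Let $A$ and $\zeta^\pm$ solve \eqref{scalars} on $[t_a,6]$, with $b=\nabla^\perp A$ and $F_{\nu,3}=\chi_2'\theta_*$. Their data are determined by $\int A(t_a)=0$ and
\[
b(t_a)=\nu\lambda\bar B_2(\lambda x_1)e_2,\qquad\zeta^\pm(t_a)=\pm\nu\lambda\bar B_3(\lambda x_1).
\]
With $\theta=\frac12(\zeta^++\zeta^-)$ and $\beta=\frac12(\zeta^+-\zeta^-)$, we define
\begin{equation}\label{F2}
u_\nu=\begin{pmatrix}v\\ \theta\end{pmatrix},\qquad B_\nu=\begin{pmatrix}b\\ \beta\end{pmatrix},\qquad
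F_\nu=\begin{pmatrix}\p_tv-\nu\Delta v-\mathbb P(b\cdot\nabla b)\\ \chi_2'\theta_*\end{pmatrix}.
\end{equation}
Since $v\cdot\nabla v=0$, both $(u_\nu,B_\nu)$ and $(u_\nu,-B_\nu)$ solve \eqref{MHD} on $[t_a,6]$ with this force. Near $t_a$ we have $v=0$, and $b$ is a shear. Hence $F_\nu$ vanishes near $t_a$ and is smooth on $[0,6]$. The energy identity for $A$ gives
\begin{equation}\label{bL2}
\|b\|_{L^2_{t,x}}\lesssim\nu^{1/2}.
\end{equation}

To state pointwise bounds, let $C_0$ be a large absolute constant and set
\[
\Gamma(t)=L^{C_0}\Big(\frac1{|t-1|+T_Q}+\frac1{|t-4|+T_J}+\frac1{|t-t_e+1|+T_J}\Big),\qquad k(t)=\Big(\frac{\Gamma(t)}\nu\Big)^{1/2}.
\]
Note that $\int_0^6\Gamma\lesssim L^C$ and $\Gamma\lesssim L^C/T_Q\lesssim L^C\nu^{-171/200}$.

\begin{lemma}\label{bounds}
On $[t_a,6]$, for $0\le j\le4$,
\begin{equation}\label{pointwise}
\|\nabla^jb\|_\infty\lesssim\nu k^{j+1},\qquad\|\nabla^j\zeta^\pm\|_\infty\lesssim
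\begin{cases}\nu\lambda k^j&t\le2,\\ k^j&t\ge2.\end{cases}
\end{equation}
In particular $b\to0$ uniformly as $\nu\to0$, and
\begin{equation}\label{grad}
\|\nabla v\|_\infty+\|\nabla b\|_\infty\lesssim\Gamma,\qquad\|\nabla\zeta^\pm\|_\infty\lesssim\Gamma+\nu\lambda^2 .
\end{equation}
\end{lemma}

\begin{proof}
While the stage $q$ of the cascade is running, $\Gamma\gtrsim L^{C_0}/T_q$ and $\lambda_q^2\le(\nu T_q)^{-1}$. By Proposition \ref{cascade}, $\|\nabla^jv\|_\infty\lesssim\Gamma k^{j-1}$ for $1\le j\le10$. Also $|\Gamma'|\le L^{-C_0}\Gamma^2$, so $\Gamma$ is comparable to $\Gamma(t)$ on an interval of length $1/\Gamma(t)$ around $t$.

Fix $(t,x)$, move to the frame of the trajectory of $v$ through this point, and rescale time by $\Gamma(t)$ and space by $k(t)$. The equation for $A$ now has unit diffusivity. On the unit cylinder its drift is bounded, with bounded spatial derivatives. By the maximum principle $\|A\|_\infty\lesssim\nu$, so interior parabolic estimates give $\|\nabla^jA\|_\infty\lesssim\nu k^j$ for $j\le8$. Near $t_a$ we use in addition the bounds on the datum, and $\lambda\lesssim k(t_a)$.

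It follows that $\|\nabla^jb\|_\infty\lesssim\Gamma k^{j-1}$. So the same argument applies to $\zeta^\pm$, whose supremum is $\lesssim\nu\lambda$ for $t\le2$ and $\lesssim1$ afterwards. This proves \eqref{pointwise}. We have $\nu k=(\nu\Gamma)^{1/2}\to0$. For \eqref{grad}, note that $\nu\lambda k\le\Gamma+\nu\lambda^2$. For $t\ge2$ we have $\Gamma\lesssim L^C/T_J\lesssim\nu^{-1/2}$, and hence $k\lesssim\nu^{-3/4}\le\nu\lambda^2$.
\end{proof}

Finally, let $v^0(t)$ be $-U(2-t)$ on $(1,2]$, $U(t-3)$ on $[3,4)$, $-U(5-t)$ on $(4,5]$, and zero otherwise. The limiting force is $F_0=(\p_tv^0,\chi_2'\theta_*)$.

\section{Proof of Theorem \ref{tA} and Theorem \ref{tB}}\label{sec:proof}

Both theorems follow from the four facts below.
\begin{itemize}
\item[(i)] There is $\sigma>0$ such that \eqref{force} holds.
\item[(ii)] For suitable $K$, $\delta_1$ and $q_0$, the reference solution is uniformly bounded, $\|u_\nu(3)\|_2\to1$, and $\sup_{[t_a,T]}\|B_\nu\|_2\to0$ for $T<4$. For small $\nu$ and $t\in[t_e,6]$,
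\[
\|u_\nu(t)\|_2+\|B_\nu(t)-B_*\|_2\le3\delta/4 .
\]
\item[(iii)] For $\eps$ as in \eqref{range}, the solution $(u,B)$ of \eqref{MHD}--\eqref{data} is smooth on $[0,6]$. It tends to zero uniformly on $[0,t_a]$, and $(u,B)-(u_\nu,\sgn(\eps)B_\nu)$ tends to zero uniformly on $[t_a,6]$. Both limits are uniform in $\eps$.
\item[(iv)] Every weak$^*$ limit point of $(u_\nu,B_\nu)$, extended by zero to $[0,t_a)$, is a weak solution of ideal MHD with force $F_0$ and zero datum.
\end{itemize}
Indeed, (i)--(iii) give Theorem \ref{tA}, uniqueness of smooth solutions being classical. For Theorem \ref{tB}, choose $\nu_j$ such that the reference solutions converge weakly$^*$, and use (ii)--(iv) together with the lower semicontinuity of the norm.

\medskip
\noindent{\bf Proof of (i).} Write $X=L^{1+\sigma}_tC^\sigma_x$. The norm in $X$ of the force \eqref{F1} is at most a constant times
\[
\nu^2\lambda^{3+\sigma}N^7\Big(\frac N{\nu\lambda^2}\Big)^{\frac1{1+\sigma}}\lesssim\nu\lambda N^8\nu^{-C\sigma}\lesssim L^C\nu^{1/50-C\sigma}.
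\]
By Proposition \ref{cascade} and interpolation, the norm in $X$ of $\p_tU$ restricted to $I_q$ is
\[
\lesssim M_q^C\lambda_q^{\sigma-1}T_q^{-2+\frac1{1+\sigma}}\lesssim M_q^C\lambda_q^{-1/20+C\sigma}.
\]
This is summable for small $\sigma$. Since $Q,J\to\infty$ and $t_e\to5$, and translations in time are continuous in $X$, we get $\p_tv\to\p_tv^0$ in $X$. On the stage $q$, the term $\nu\Delta v$ obeys the same bound multiplied by $\nu\lambda_q^2T_q\le\nu^{1/20}$, so it tends to zero. Finally, $\mathbb P$ is bounded on $C^\sigma$, and \eqref{pointwise} gives $\|b\cdot\nabla b\|_{C^\sigma}\lesssim\nu^2k^{3+\sigma}$. Therefore
\[
\|\mathbb P(b\cdot\nabla b)\|_X\lesssim\nu^{1/2-C\sigma}\int_0^6\Gamma^{3/2}dt\lesssim L^C\nu^{-C\sigma}(\nu/T_Q)^{1/2}\lesssim L^C\nu^{29/400-C\sigma}.
\]
All the errors tend to zero if $\sigma$ is small.

\medskip
\noindent{\bf Proof of (ii).} The uniform bound follows from Proposition \ref{cascade} and Lemma \ref{bounds}. On $[t_a,2]$ we have $|\zeta^\pm|\lesssim\nu\lambda\to0$. Let $\psi$ solve $\p_t\psi+v^0\cdot\nabla\psi=\chi_2'\theta_*$ with $\psi(2)=0$. It is smooth on $[2,4)$, and $\psi(3)=\theta_*$. By \eqref{compare} and \eqref{bL2}, both $\zeta^+$ and $\zeta^-$ converge to $\psi$ in $L^\infty((2,T);L^2)$, for every $T<4$. This proves the claims on $u_\nu(3)$ and on $B_\nu$ before time $4$.

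Put $\delta_2=\delta_1+q_0^{-1}$. In the rest of this step, $C_\delta$ denotes constants that depend only on $\varphi$. By Proposition \ref{amp}(b), $\|A(t_a)-K\nu\sin(\lambda x_1)\|_2\le C\delta_1K\nu$. Apply Lemma \ref{transfer} to $A/(K\nu)$ with $g=\sin x_1$, first backwards on $[t_a,2]$ and then forwards on $[3,t_c]$. On $[2,3]$ use \eqref{compare} with the function $\sin x_1$. Apply Lemma \ref{transfer} also to $\zeta^\pm$ on $[3,t_c]$, which is allowed by \eqref{bL2}. For small $\nu$ we obtain
\begin{equation}\label{tc}
\|A(t_c)-K\nu\sin(\lambda_Jx_1)\|_2\le C\delta_2K\nu,\qquad\|\zeta^\pm(t_c)-\theta_*(\lambda_J\cdot)\|_2\le C_\delta\delta_2 .
\end{equation}

On $[t_c,t_c+T_c]$ we have $v=0$. Use the variables $y=\lambda_Jx$ and $s=K\nu\lambda_J^2(t-t_c)\in[0,\pi/2]$. Then $A=K\nu e^{-s/K}\sin y_1+A'$, where $A'$ solves the heat equation. By \eqref{tc} and the energy identity for $A'$,
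\[
\int_{t_c}^{t_c+T_c}\|\nabla A'\|_2\,dt\le\Big(\frac{T_c}{2\nu}\Big)^{1/2}\|A'(t_c)\|_2\le\frac{C\delta_2\sqrt K}{\lambda_J}.
\]
We compare $\zeta^\pm$ with
\[
\psi^\pm=\varphi(y_1)\sin(y_2\pm s\cos y_1),
\]
which is transported by $\mp K\nu\lambda_J\cos y_1\,e_2$ and satisfies $\|\nabla^j\psi^\pm\|_\infty\le C_\delta\lambda_J^j$ for $j=1,2$. In \eqref{compare}, the diffusion and the factor $1-e^{-s/K}$ each contribute at most $C_\delta/K$. The field $\nabla^\perp A'$ contributes at most $C_\delta\delta_2\sqrt K$. At $s=\pi/2$, the condition on the support of $\varphi$ gives $\|\psi^\pm\mp\beta_*(\lambda_J\cdot)\|_2\le\delta/16$.

Now apply Lemma \ref{transfer} backwards on $[t_c+T_c,t_e]$, with $g=\pm\beta_*$, and then \eqref{compare} with $\psi=\pm\beta_*$ on $[t_e,6]$. We find
\[
\|\zeta^\pm(t)\mp\beta_*\|_2\le\frac\delta{16}+C_\delta\Big(\frac1K+\delta_2\sqrt K\Big)+o(1),\qquad t\in[t_e,6].
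\]
Choose first $K$ large, and then $\delta_1$ and $q_0^{-1}$ small, so that the right-hand side is at most $\delta/4$ for small $\nu$. Then $\|\theta\|_2+\|\beta-\beta_*\|_2\le\delta/2$. Since $v=0$ on $[t_e,6]$ and $b\to0$, this proves (ii).

\medskip
\noindent{\bf Proof of (iii).} On $[0,t_0]$ the solution is stationary. On $[t_0,t_a]$ it is
\[
(u,B)(t,x)=\nu\lambda\,(\tilde u,\tilde B)\big(\nu\lambda^2(t-t_0),\lambda x\big),
\]
where $(\tilde u,\tilde B)$ is the solution of Proposition \ref{amp} with seed $\eps/(\nu\lambda)$. By \eqref{range}, this seed is admissible for small $\nu$. Hence the solution is bounded on $[0,t_a]$ by $\nu\lambda N^3\to0$, and
\begin{equation}\label{err}
\big\|(u,B)(t_a)-(u_\nu,\sgn(\eps)B_\nu)(t_a)\big\|_{H^2}\lesssim\lambda^2|\eps| .
\end{equation}
Moreover $(u,B)(t_a)$ has period $2\pi/(\lambda N)$ in $x_3$.

We estimate \eqref{lin} around the reference solution, for perturbations with this period. The coefficients do not depend on $x_3$, so the Fourier modes in $x_3$ decouple.

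A nonzero mode has frequency at least $\lambda N$. By \eqref{grad} and the energy inequality, the growth rate of its $L^2$ norm is at most
\[
O(\Gamma+\nu\lambda^2)-\nu\lambda^2N^2\lesssim\Gamma ,
\]
because $N\to\infty$. In other words, the instabilities of the steep vertical flow are suppressed by the short period inherited from the amplifier.

For the zero mode, the horizontal components satisfy a closed system, in which only $\nabla v$ and $\nabla b$ appear. Their growth rate is $\lesssim\Gamma$. The vertical components are then passive scalars with sources $-e_h^\mp\cdot\nabla\zeta^\pm$, which cost only a power of $\nu^{-1}$.

Since $\int\Gamma\lesssim L^C$, Lemma \ref{stab} applies for small $\nu$, with $\Lambda=\exp(L^C)$ and $R=\nu^{-C}$. If $C_*$ is large, the right-hand side of \eqref{err} is smaller than any fixed power of $(R\Lambda)^{-1}$. So the solution is smooth on $[t_a,6]$, and its distance in $H^2$ from $(u_\nu,\sgn(\eps)B_\nu)$ tends to zero uniformly in $\eps$. Since $H^2(\T^3)\subset L^\infty(\T^3)$, this proves (iii).

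\medskip
\noindent{\bf Proof of (iv).} We have $v\to v^0$ strongly in $L^2_{t,x}$ and $b\to0$ uniformly, while $\theta$ and $\beta$ are bounded. The data at time $t_a$ tend to zero uniformly. So we can pass to the limit in the weak form of
\[
\p_t\theta+\diver(v\theta-b\beta)=\nu\Delta\theta+\chi_2'\theta_*,\qquad\p_t\beta+\diver(v\beta-b\theta)=\nu\Delta\beta .
\]
Any weak$^*$ limit point has the form $u^0=(v^0,\theta^0)$, $B^0=(0,0,\beta^0)$. It is independent of $x_3$, and
\[
\p_t\theta^0+\diver(v^0\theta^0)=\chi_2'\theta_*,\qquad\p_t\beta^0+\diver(v^0\beta^0)=0,
\]
with zero data. Since $v^0$ is a shear at each time, and $\diver(B^0\otimes B^0)=0$, these are the equations of ideal MHD with force $F_0$ and zero pressure. The same holds for $(u^0,-B^0)$. \qed

\end{document}
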